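# Hyperbolicity of renormalization for smooth unimodal maps of arbitrary combinatorial type

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Faria, de Melo and Pinto established the hyperbolic picture of renormalization for $C^r$ unimodal maps of bounded type. We remove the restriction on the combinatorics when $r>6$. Every infinitely renormalizable combinatorial class is an embedded $C^1$ submanifold of codimension one, and the tangent spaces vary continuously from class to class. Renormalization contracts each class exponentially in the $C^r$ norm and expands the transversal direction exponentially, at rates independent of the combinatorics. The main tool is an estimate for the linearized conjugacy equation which is uniform over all smooth maps near a quadratic-like map.

**Contents**

1. Introduction
2. Preliminaries and statements of results
3. Two consequences of the a priori bounds
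4. Counting visits near the real line
5. The linearized conjugacy equation
6. The local stable sets are graphs
7. Transversal expansion
8. Proof of the hyperbolic picture

## 1. Introduction

Feigenbaum, and Coullet and Tresser, proposed that the universal scaling laws of unimodal families come from the hyperbolicity of a renormalization operator. For quadratic-like maps this is now a theorem. The case of bounded type is due to Sullivan [Su], McMullen [Mc] and Lyubich [Ly2]. Lyubich [Ly3] then treated the *full renormalization horseshoe*, which contains all real combinatorial types (see also [AL2]).

For finitely smooth maps, Davie [Da] handled period doubling. Exponential convergence for bounded type was proved in [MP] and [AMM]. De Faria, de Melo and Pinto [FMP] obtained the hyperbolic picture for bounded type, with local stable manifolds for $r\ge 2+\alpha$ and global ones for $r\ge3+\alpha$, where $\alpha$ is close to one.

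Less is known for arbitrary type. Complex bounds hold for $C^3$ maps [CST], and conjugacy classes of *analytic* maps are manifolds [ALM], [CS]. For critical circle maps, exponential convergence holds in finite smoothness for all rotation numbers [GMM]. To our knowledge, neither exponential convergence nor the manifold structure was known for smooth unimodal maps of unbounded type. We prove both, together with transversal expansion.

The difficulty is that one renormalization step may now involve arbitrarily many iterates, so estimates on composition operators give nothing uniform. We study instead the equation $v=\alpha\circ f-f'\alpha$. Its dual concerns quadratic differentials $q$ that are almost invariant under an asymptotically holomorphic extension of $f$. The measure $|q|$ is then almost invariant too, so it gives little mass to sets that orbits seldom visit. A Koebe-type argument, using no combinatorial information, shows that such sets fill a definite part of every hyperbolic disk off the real line. Since $q$ is holomorphic, this controls $q$ everywhere.

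Several ideas are borrowed.

- The $L^1$ contraction of quadratic differentials, and the study of its equality case, go back to Thurston. They were applied to transversality by Tsujii [Ts], Levin [Le] and A. Epstein; see [LSS].
- The linearized equation is central to [Ly2] and [ALM].
- Expansion of the hyperbolic metric by asymptotically holomorphic maps appears in [CFS], and comparisons between returning and escaping area appear in [AL1].
- Deducing convergence from shadowing by analytic maps and a Lipschitz estimate follows [MP] and [GMM].

## 2. Preliminaries and statements of results

### 2.1. Unimodal maps and renormalization

We use the spaces of [FMP]. Let $I=[-1,1]$ and $Q(x)=x^2$. Let $\mathbb B^t$ consist of the functions $\varphi\circ Q$ with $\varphi\in C^t[0,1]$ and $\varphi(0)=0$, with norm $\|\varphi\circ Q\|_t=\|\varphi\|_{C^t}$. Let $\mathbb V^r\subset1+\mathbb B^r$ consist of the maps $f=\phi\circ Q$ with $\phi'<0$ and $\phi(1)>-1$.

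The map $f$ is *renormalizable* if, for some $p>1$ and $\lambda=f^p(0)$, the iterate $f^p$ is a unimodal self-map of $\lambda I$. With the least such $p$, set $Rf(x)=\lambda^{-1}f^p(\lambda x)$. For infinitely renormalizable $f$, write
$$f_n(x)=R^nf(x)=\lambda_n^{-1}f^{p_n}(\lambda_nx),\qquad c_j=f^j(0).$$
The intervals $\Delta_{j,n}=f^j(\lambda_nI)$, $0\le j<p_n$, are disjoint. We put $\Delta_{p_n,n}=\Delta_{0,n}$, and drop $n$ when it is clear. Let $W(f)\subset\mathbb V^r$ be the set of maps with the same combinatorial type as $f$, or equivalently the same kneading sequence.

Throughout, $r>6$, and $\gamma,k,s$ are non-integers with
$$4<\gamma,\qquad \gamma+1<k,\qquad k+1<s<r .$$
By the estimates on composition in [FMP, §8], near an infinitely renormalizable map $R^n$ is $C^1$ from $\mathbb V^r$ to $\mathbb V^k$, and is continuous on $\mathbb V^r$ for the $C^s$ topology. Its derivative extends to a bounded operator on $\mathbb B^k$.

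Put $L_f\alpha=\alpha\circ f-f'\alpha$. If $v=L_f\alpha$, the derivative of $f^p(x)$ in the direction $v$ telescopes to
$$\alpha(f^p(x))-Df^p(x)\,\alpha(x).\tag{2.1}$$

### 2.2. Known results

A *real quadratic-like map* will mean an even quadratic-like map $g:U\to V$ that commutes with complex conjugation and satisfies $g(0)=1$ and $g(I)\subset I\subset U$. We take the boundaries smooth. The filled Julia set meets $\mathbb R$ in $[\beta,-\beta]$, where $\beta=\beta(g)\le-1$ is a repelling fixed point.

The first theorem combines the real bounds ([Su], [MS, Ch. VI]) with the complex bounds for smooth maps [CST, Theorem 1.2]. In it, $\phi$ is extended slightly beyond $[0,1]$ in any $C^3$ way.

**Theorem 2.1.** *There are constants $C_0$ and $\theta_0<1$, and a compact family $\mathcal K$ of real quadratic-like maps, such that the following holds for every infinitely renormalizable $f\in\mathbb V^3$ and all large $n$.*

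(a) *The intervals of level $n+l$ inside $\Delta_{j,n}$ have total length at most $C_0\theta_0^l|\Delta_{j,n}|$.*

(b) *There are maps $g_n:U_n\to V_n$ in $\mathcal K$ with $\sup_{U_n\cap\mathbb R}|f_n-g_n|\to0$. For $1\le j\le p_n$, the inverse branch $h_j$ of $f^{p_n-j}$ along the critical orbit is defined on $\lambda_n(V_n\cap\mathbb R)$, with distortion at most $C_0$.*

**Theorem 2.2** ([Ly1], [GS], [Ly3], [AL2]). *Two infinitely renormalizable real quadratic-like maps of the same type are hybrid equivalent. Their $n$-th renormalizations are $C\theta_1^n$-close on $I$, where $\theta_1<1$ is absolute and $C$ depends only on a lower bound for their moduli. Every type is represented in the full horseshoe.*

We need two more facts. An analytic arc of quadratic-like maps either lies in a given hybrid class or meets it discretely ([DH], [Ly2]). Hyperbolic maps are dense among smooth unimodal maps [Ko]. Since a smooth map near an even one is conjugate to a nearby even map, it follows that

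$$\text{no nonempty $C^s$-open subset of $\mathbb V^r$ consists of infinitely renormalizable maps.}\tag{2.2}$$

### 2.3. Hyperbolicity of renormalization

**Theorem 2.3** (Hyperbolic picture for all types). *Let $r>6$, and let $k\in(5,r-1)$ be a non-integer. There is $\theta=\theta(r,k)<1$ such that the following holds for every infinitely renormalizable $f\in\mathbb V^r$.*

(i) *$W(f)$ is an embedded $C^1$ submanifold of $\mathbb V^r$ of codimension one. Its tangent space at $f$ is the kernel in $\mathbb B^r$ of a functional $\pi_f\in(\mathbb B^k)^*$ of norm one. Up to sign, $\pi_f$ is continuous on the set of all infinitely renormalizable maps.*

(ii) *For each $\tilde f\in W(f)$ there is $C$ with $\|R^nf-R^n\tilde f\|_r\le C\theta^n$ for all $n$. In particular, $R^nf$ is exponentially asymptotic in $C^r$ to an orbit of the full horseshoe.*

(iii) *$\pi_{f_n}\circ DR^n(f)=\delta_n\pi_f$, where $|\delta_n|\ge c\,\theta^{-n}$ for some $c=c(f)>0$.*

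For a function $\alpha$ on $I$, let $\|\alpha\|_Z$ be the least constant such that
$$\Big|\sum a_j\alpha(x_j)\Big|\le\|\alpha\|_Z\int_V\Big|\sum\frac{a_j}{z-x_j}\Big|$$
for all finite sums with $a_j\in\mathbb R$ and $x_j\in I$. This is a Zygmund-type norm. Bounded sets for it are uniformly bounded and equicontinuous, and $\|\alpha\|_Z\le C\|\alpha\|_{C^1}$.

**Theorem 2.4.** *For every real quadratic-like $g:U\to V$ there are a polynomial $0\ne\mathbf u\in\mathbb B^r$ and a constant $C$ with the following property. If $f$ is $C^s$-close to $g$ and $f(I)\subset I$, then every $v\in\mathbb B^k$ can be written as*
$$v=L_f\alpha+t\,\mathbf u,\qquad\alpha(0)=0,\qquad\|\alpha\|_Z+|t|\le C\|v\|_k .$$

*Remark.* For bounded type, [FMP] needs fewer derivatives and also proves that the holonomy is $C^{1+\beta}$. We make no claim about the regularity of the holonomy, and we leave open the range $r\le6$ for unbounded type. Our threshold is the exponent $4$ in Koebe's distortion of area, plus two derivatives spent in Lemma 5.1. We do not expect it to be sharp.

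## 3. Two consequences of the a priori bounds

In this section $f\in\mathbb V^r$ is infinitely renormalizable. We approximate $f_n$ by analytic maps, and find free space around most central intervals.

**Lemma 3.1.** *There are even, real-symmetric holomorphic maps $e_n$ with $e_n(0)=1$, such that $e_n-g_n\to0$ uniformly on $g_n^{-1}(U_n)$ and $\|f_n-e_n\|_r\le C\theta_0^n$. The same $C^r$ estimate holds on the real trace of $g_n^{-1}(U_n)$.*

*Proof.* Write $f_n=\phi_n\circ Q$, $Z=V_n\cap\mathbb R$ and $Z_j=h_j(\lambda Z)$. Then $\sum|Z_j|\le C\theta_0^n$. Up to scaling, $\phi_n^{-1}|Z$ is an alternating composition of restrictions of $\phi^{-1}$ and of square roots.

Rescale all intermediate intervals to $[0,1]$, and number the factors in the order they are applied. The restrictions of $\phi^{-1}$ become maps $\eta_j$ with $\sum\|\eta_j-\mathrm{id}\|_{C^r}\le C\theta_0^n$. Let $\Theta_j$ be the partial compositions, and $\Sigma_j$ the same compositions with all $\eta$'s deleted.

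The tails of the original composition are uniformly Lipschitz. Deleting the $\eta$'s one at a time, starting with the first, therefore gives $|\Sigma_j-\Theta_j|\le C\theta_0^n$. Each $\Sigma_j$ is univalent on $(\mathbb C\setminus\mathbb R)\cup(0,1)$, so the $\Sigma_j$ lie in a compact family of univalent maps.

Now $\Sigma_p^{-1}\Theta_p$ is the composition of the maps $\Sigma_{j-1}^{-1}\eta_j\Sigma_{j-1}$. On compact subintervals, their $C^r$ distances to the identity have sum $O(\theta_0^n)$. Hence so does their composition, and its inverse.

Undoing the rescaling, we get a univalent map $\Sigma$ on $(\mathbb C\setminus\mathbb R)\cup Z\supset V_n$ whose inverse approximates $\phi_n$ as required. After an exponentially small translation, $\Sigma(1)=0$. Put $e_n=\Sigma^{-1}\circ Q$. Convergence on the real line and normality give $e_n-g_n\to0$. ∎

The Schwarzian derivative of $e_n$ is at most that of $Q$, so $f_n$ has negative Schwarzian for large $n$. For such a map, the central interval is the largest one at each level (Guckenheimer; see [FMP, §5.2]).

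Call the level $n$ *bad* if $p_n=2p_{n-1}$ and $p_{n+1}\ne2p_n$, and *good* otherwise. A bad level is preceded by a good one.

**Lemma 3.2.** *There is an absolute $c_0>0$ such that, for all large good $n$, the intervals $\Delta_{j,n}$ with $0<j<p_n$ are at distance at least $c_0|\lambda_n|$ from $\lambda_n[\beta(g_n),-\beta(g_n)]$.*

*Proof.* Otherwise there is a sequence of maps and good levels along which $g_n\to g$ and the relative distance of some $\Delta_j$ tends to zero. By Lemma 3.1, $f^p$ has a fixed point $b$ near $\lambda\beta(g)$ and is uniformly expanding near $b$. The interval $J$ bounded by $\pm b$ is periodic, so the intervals $f^j(J)\supset\Delta_j$ have disjoint interiors.

The interval $\Delta_j$ is $f^p$-invariant and has endpoints $c_j$ and $c_{j+p}$. It cannot approach $-b$, because then it would approach $b$ as well. So one endpoint approaches $b$. This endpoint is not $c_j$, for then both would approach $b$, contradicting invariance.

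The points $c_j,c_{j+p},f^j(b)$ occur in this order. Thus $f^j(b)$ is a fixed point of $f^p$ between $c_{j+p}$ and $b$, and so equals $b$. It follows that $p_n=2j=2p_{n-1}$.

Applying $f^j$, which is a rescaling of $f_{n-1}$, shows that $c_{2p}$ approaches $b$. Hence $g(1)=\beta(g)=-1$. Then $p_{n+1}\neq2p_n$, and the level is bad. ∎

## 4. Counting visits near the real line

Fix a real quadratic-like map $g=\phi_g\circ Q:U\to V$. Let $f=\phi\circ Q$, with $\varepsilon=\|f-g\|_s$ small. Our aim is a weighted estimate for almost invariant quadratic differentials. Constants depend only on $g$ and the exponents. We write $z=x+iy$.

### 4.1. The complex extension

For non-integer $t>2$, a $C^t$ function $w$ on a fixed subinterval of $I$ has an asymptotically holomorphic extension $\tilde w\in C^t(\mathbb C)$ [Dy]. It is linear in $w$, real-symmetric, supported in a fixed compact subset of $U$, and satisfies
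$$|\bar\partial\tilde w|+|y|\,|\nabla\bar\partial\tilde w|\le C\|w\|_{C^t}|y|^{t-1}.$$
Apply this to $\phi\circ\phi_g^{-1}-\mathrm{id}$. We get a diffeomorphism $\Psi$ of $V$ such that $F=\Psi\circ g:U\to V$ extends $f$. Its inverse $\Xi$ fixes $1$ and satisfies
$$\|\Xi-\mathrm{id}\|_{C^s}\le C\varepsilon,\qquad|\bar\partial\Xi|+|y|\,|\nabla\bar\partial\Xi|\le C\varepsilon|y|^{s-1}.\tag{4.1}$$

Off the real line, the inverse branches of $F$ are $H_\pm=G_\pm\circ\Xi$, where $G_\pm$ are those of $g$. Identifying $z$ with $\bar z$, we regard $H_\pm$ as embeddings of $V^+=V\cap\{y>0\}$ into itself, with disjoint images. A *word* is a composition of these maps. A point of $V^+$ is *omitted* if it lies in neither image. Points outside $U$ and points of the imaginary axis are omitted.

In the next two lemmas, the distance $d$, areas, gradients, norms and Jacobians $J_h$ refer to the hyperbolic metric of $V^+$, of curvature $-1$.

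**Lemma 4.1.** *Given $\eta>0$, the following holds for small $\varepsilon$ and every word $h$.*

(i) *$\|Dh\|\le J_h^{1/3}\le1$.*

(ii) *$|\nabla\log J_h|\le4+\eta$.*

(iii) *If $h=H_\pm\circ h^-$, then $\|Dh\|^2\le2J_h\,J_{h^-}^{-\eta}$.*

(iv) *If $w_*$ is omitted, then $-\log J_{H_\pm}(w)\ge c\,e^{-2d(H_\pm(w),w_*)}$.*

*Proof.* Let $G=G_\pm$ and $a=1-\|DG\|$. Pick's inequality $|a_2|\le2|a_1|(1-|a_1|)$ for univalent self-maps of the disk fixing $0$ says that
$$|\nabla\log\|DG\||\le2a.$$
Hence $|\nabla\log a|\le2$, and $a\ge cy^2$ on compact subsets of $V$.

The hyperbolic density is $1/y$ times a smooth function that is even in $y$ and equal to $1$ on $\mathbb R$. So $\log J_\Xi$ is even in $y$, vanishes on $\mathbb R$, and is $O(\varepsilon)$ in the Euclidean $C^2$ norm. Both it and its hyperbolic gradient are therefore $O(\varepsilon y^2)$.

Together with (4.1), this shows that both singular values of $DH_\pm$ are $(1-a)e^{O(\varepsilon a)}$, where $a$ is evaluated at $\Xi(w)$. This gives (i) and (iii). It also gives
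$$|\nabla\log J_{H_\pm}|\le(4+C\varepsilon)(1-\|DH_\pm\|).$$
If the successive factors of $h$ have derivatives of norms $t_1,t_2,\dots$, then $\sum_j(1-t_j)\prod_{i<j}t_i\le1$. This proves (ii).

Finally, $G$ maps into $V^+\setminus\{w_*\}$. By the Schwarz lemma,
$$\|DG\|\le\frac{2t\log(1/t)}{1-t^2}\le1-c(1-t)^2,\qquad t=\tanh\tfrac12d(G(\cdot),w_*).$$
This proves (iv). ∎

### 4.2. The expected number of visits

Fix an omitted point $w_*$, and let $B_l$ be the disk of radius $l$ about it. Write $z_n=F^n(z)$ as long as this is defined and non-real. Let $N_l(z)$ be the number of $n\ge0$ such that $z_n\in B_l$ and $z_0,\dots,z_{n-1}\notin B_2$.

**Lemma 4.2.** *For small $\eta$, every disk $B$ of radius one and every integer $l\ge1$,*
$$\int_BN_l\le Cl^3e^{(4+26\eta)l}.$$
*The constant is independent of $B$ and $w_*$.*

*Proof.* Call a word $h$ *long* if $J_h(w_*)\le e^{-20l}$, and *short* otherwise. By Lemma 4.1, a long word has $\operatorname{diam}h(B_l)<1$, and a short word has $J_h\ge e^{-25l}$ on $B_l$. To a visit at time $n$ we attach the word $h$ of length $n$ with $h(z_n)=z$.

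Suppose $h$ is short. Each earlier visit to $B_l$ contributes at least $ce^{-2l}$ to $-\log J_h(z_n)$, by (iv). So each orbit has at most $Cle^{2l}$ visits with short words.

Let $\mathcal W$ be the set of long words attached to counted visits of points of $B$. These visits contribute at most $\sum_{h\in\mathcal W}\operatorname{area}h(B_l)$.

Write $h=h''\circ h'$, where $h'$ is the shortest long right factor. By (ii) and (iii),
$$\|Dh'\|^2\le2e^{(4+26\eta)l}J_{h'}(w_*)\quad\text{on }B_l.$$
Also, $J_{h''}$ has bounded distortion on $h'(B_l)$. Therefore
$$\operatorname{area}h(B_l)\le Cl^2e^{(4+26\eta)l}J_h(w_*)\le Cl^2e^{(4+26\eta)l}\operatorname{area}h(B_1).$$
All the sets $h(B_1)$, $h\in\mathcal W$, lie within distance one of $B$. It remains to show that they overlap at most $Cl$ times.

Suppose a point belongs to $M$ of them. The corresponding words have distinct lengths. Let $h_1$ be the shortest and $h_M=h_1\circ\tilde h$ the longest. The orbit of the point visits $B_1$ at $M$ times, so $J_{\tilde h}(w_*)\le Ce^{-cM}$ by (iv) and (ii).

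If $M>Cl$, then $\tilde h$ is long. As $\tilde h(B_l)$ meets $B_1$, it lies in $B_2$. Every point of $h_M(B_l)$ then enters $B_2$ before time $|h_M|$, contradicting $h_M\in\mathcal W$. ∎

### 4.3. Almost invariant differentials

From now on, integrals are taken with respect to Euclidean area. For an orientation-preserving local diffeomorphism $H$, put
$$H^*q=(q\circ H)(\partial H)^2\big(1-|\bar\partial H/\partial H|^2\big).$$
Then $\int_A|H^*q|=\int_{H(A)}|q|$. Using the actual branches of $F^{-1}$, set $Sq=H_+^*q+H_-^*q$.

We need Luecking's theorem on dominating sets [Lu]. *If a measurable set $\Gamma\subset\mathbb D$ fills at least half of each hyperbolic disk of radius one, then*
$$\int_{\mathbb D}|q|(1-|z|)^\gamma\le C_\gamma\int_\Gamma|q|(1-|z|)^\gamma$$
*for every holomorphic $q$ for which the left side is finite.*

**Proposition 4.3.** *Let $q\in L^1(V)$ be real-symmetric and holomorphic off $\mathbb R$. For every omitted $w_*$,*
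$$\int_Ve^{-\gamma d(\cdot,w_*)}|q|\le C\Big(\|q-Sq\|_{L^1}+\int_{B_2\cap U}|q|\Big).$$

*Proof.* Put $\omega=e^{-\gamma d(\cdot,w_*)}$ and $E=\|q-Sq\|_{L^1}$. Let $\mathcal G(z)$ be the sum of $\omega(z_n)$ up to and including the first entry into $B_2$.

Choose $\eta$ with $4+26\eta<\gamma$. By Lemma 4.2, $\mathcal G$ has bounded mean on every hyperbolic unit disk. So there is a constant $A$ such that $\Gamma=\{\mathcal G\le A\}$ fills half of each of them.

Let $Y\supset B_2\cap U$ be a symmetric set. Let $\mathcal G_Y\le\mathcal G$ be the sum of $\omega(z_n)$ strictly before the first entry into $Y$. Put $\varphi=\min(\mathcal G_Y,A)$, and set $\varphi\circ F=0$ outside $U$. With $Y^{\rm ex}=\{z\in Y\cap U:F(z)\notin Y\}$, we have
$$\varphi-\varphi\circ F\ge\omega1_{\Gamma\setminus Y}-A1_{Y^{\rm ex}},\qquad\int\varphi|q|\le\int(\varphi\circ F)|q|+AE .$$
Hence
$$\int_{\Gamma\setminus Y}\omega|q|\le A\Big(E+\int_{Y^{\rm ex}}|q|\Big).\tag{4.2}$$
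Take $Y=B_2\cap U$. Apply Luecking's theorem to $q\,dz^2$ in a uniformizing coordinate of $V^+$ centered at $w_*$. ∎

For later use, note that (4.2) only requires $q$ to be integrable on $V\setminus Y$ and on $Y^{\rm ex}$.

## 5. The linearized conjugacy equation

In this section we prove Theorem 2.4 by duality. We keep the setting of §4 and assume $f(I)\subset I$.

### 5.1. The push-forward operator

Let $\mathcal Q$ be the real vector space of integrable, real-symmetric meromorphic functions on $V$ with finitely many poles, all simple and in $I$. Let $\mathcal O\subset\mathcal Q$ be the holomorphic ones, and put $\mathcal O_1=\mathcal O\oplus\mathbb R\frac1{z-1}$.

Fix $w_0\in V^+$ whose disk of radius two misses $U$, and set
$$\|q\|_*=\int_Ve^{-\gamma d(\cdot,w_0)}|q|,\qquad\langle q,w\rangle=\sum_x w(x)\operatorname{res}_xq .$$
The weight is comparable to $|y|^\gamma$ on compact subsets of $V$. Since $\langle q,w\rangle=-\frac1\pi\int q\,\bar\partial\tilde w$,
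$$|\langle q,w\rangle|\le C\|q\|_*\|w\|_{C^{\gamma+1}}.\tag{5.1}$$
Let $g_*q=G_+^*q+G_-^*q$. As $G_\pm$ contract $d$, we have $\|g_*q\|_*\le C\|q\|_*$.

**Lemma 5.1.** *There is a linear operator $T=T_f:\mathcal Q\to\mathcal Q$ with the following properties.*

(i) *A pole at $x\ne0$ with residue $a$ produces a pole at $f(x)$ with residue $a/f'(x)$. The only other possible pole of $Tq$ is at $1$.*

(ii) *$\|Tq-Sq\|_{L^1}\le C\varepsilon\|q\|_*$.*

(iii) *$|Tq-g_*q|\le C\varepsilon\|q\|_*$ on $V\setminus U$.*

(iv) *$\|Tq-g_*q\|_{L^1}\le C\varepsilon\|q\|_{L^1}$ for $q\in\mathcal O$.*

*Proof.* Let $q_1=g_*q\in\mathcal Q$ and $q_2=(q_1\circ\Xi)(\partial\Xi)^2$. Since $\Xi$ is conformal along $\mathbb R$, the function $q_2$ has the polar parts described in (i), up to locally bounded terms. Away from the poles, $b=\bar\partial q_2$ is supported in a fixed compact subset of $U$, and
$$|b|\le C\varepsilon\big(|y|^{s-1}|q_1'\circ\Xi|+|y|^{s-2}|q_1\circ\Xi|\big).$$
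Cauchy's estimate and $s-2>\gamma$ give $\|b\|_{L^1}\le C\varepsilon\|q\|_*$. Define
$$Tq=q_2-\frac1{\pi z}*b .$$
This function is meromorphic, and (i) and (iii) follow. So does (ii), since $Sq=q_2(1-|\bar\partial\Xi/\partial\Xi|^2)$. For (iv), use $q_1\in\mathcal O_1$ and $|\Xi(z)-z|\le C\varepsilon|z-1|$. ∎

Apply Proposition 4.3 with $w_*=w_0$, and absorb the error in (ii). For small $\varepsilon$ we obtain the basic estimate
$$\boxed{\ \|q\|_*\le C\|q-Tq\|_{L^1}\quad\text{for all }q\in\mathcal Q.\ }\tag{5.2}$$

### 5.2. The obstruction is one-dimensional

The operator $g_*:\mathcal O\to\mathcal O_1$ is compact, and $1-g_*$ is injective by (5.2). Hence $1-g_*:\mathcal O\to\mathcal O_1$ has closed range of codimension one. Choose $\chi\in\mathcal O_1$ outside this range. Let $\Lambda_0$ be the functional that vanishes on the range and has $\Lambda_0(\chi)=1$.

For $\psi\in\mathcal O$ we have $|\Lambda_0\psi|=|\Lambda_0g_*\psi|\le C\int_U|\psi|$. By the maximum principle and the Hahn–Banach theorem, $\Lambda_0$ extends to $\mathcal Q$ with
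$$|\Lambda_0q|\le C\int_{V\setminus U}|q|.$$
The functional $\Lambda_0(1-g_*)$ vanishes on $\mathcal O$, so
$$\Lambda_0(q-g_*q)=\langle q,u\rangle,\qquad u(x)=\Lambda_0(1-g_*)\tfrac1{z-x}.$$
The function $u$ is real analytic near $I$.

By Lemma 5.1(iv), $\mathcal O_1=(1-T)\mathcal O\oplus\mathbb R\chi$. Thus, if $q-Tq\in e+\mathcal O_1$, we may change $q$ by an element of $\mathcal O$ so that $q-Tq=b\chi+e$ with $b\in\mathbb R$. Applying $\Lambda_0$ and Lemma 5.1(iii) gives
$$b=\langle q,u\rangle+O(\|e\|_{L^1}+\varepsilon\|q\|_*).\tag{5.3}$$
Combining (5.1)–(5.3), we find for every $q\in\mathcal Q$
$$|\langle q,w\rangle|\le C\|w\|_{C^{\gamma+1}}\big(\operatorname{dist}_{L^1}(q-Tq,\mathcal O_1)+|\langle q,u\rangle|\big).\tag{5.4}$$

### 5.3. Proof of Theorem 2.4

Write $v=w\circ f$ with $\|w\|_{C^k(I)}\le C\|v\|_k$. By (5.4) and Hahn–Banach, there are a number $t$ and a functional $\Lambda$ on $\mathcal Q$ vanishing on $\mathcal O_1$ such that
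$$\langle q,w\rangle=\Lambda(q-Tq)+t\langle q,u\rangle,\qquad\|\Lambda\|+|t|\le C\|v\|_k .$$
Put $\xi(x)=\Lambda\frac1{z-x}$. Then $\|\xi\|_Z\le\|\Lambda\|$ and $\xi(1)=0$. Taking $q=1/(z-x)$ shows that $\alpha=w-tu-\xi$ satisfies
$$f'\alpha=-\xi\circ f,\qquad\alpha(0)=0.$$
Hence $L_f\alpha=(w-tu)\circ f$. Equivalently,
$$v=L_f\big(\alpha+tu(1)\,\mathrm{id}\big)+t\,\mathbf u_f,\qquad\mathbf u_f=u\circ f-u(1)L_f(\mathrm{id})\in\mathbb B^k .$$

The vector $\mathbf u_f$ depends continuously on $f$ in the $C^s$ topology. Choose a nonzero polynomial $\mathbf u$ very close to $\mathbf u_g$. Replacing $\mathbf u_f$ by $\mathbf u$ leaves a remainder of norm at most $\|v\|_k/2$. Iterating and summing finishes the proof. ∎

## 6. The local stable sets are graphs

We first construct the classes of maps with a periodic critical point. We then squeeze the infinitely renormalizable classes between them.

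Choose $x_0$ with $\mathbf u(x_0)\ne0$, and write elements of $1+\mathbb B^r$ as $g+w+t\mathbf u$ with $w(x_0)=0$. For small $\delta$, the *chart* at $g$ is
$$\mathcal N=\{\|w\|_s<\delta^2,\ |t|<\delta\}.$$
Its *inner part* is given by $|t|<\delta/4$. A *graph* will mean a graph $t=\tau(w)$ over the whole ball $\|w\|_s<\delta^2$.

### 6.1. Superstable maps

Let $f\in\mathcal N$ be *superstable*, meaning that $0$ has some minimal period $p$. Then $f(1)>-1$. The function $P(f)=f^p(0)$ has derivative
$$DP(f)(w\circ f)=\langle q^0,w\rangle,\qquad q^0=\sum_{j=1}^p\frac{Df^{p-j}(c_j)}{z-c_j}.$$
By Lemma 5.1(i), $q^0-Tq^0\in\mathcal O_1$. By §5.2 and (5.2), there is a unique $q_f\in\mathbb Rq^0+\mathcal O$ with
$$q_f-Tq_f=\chi,\qquad\text{and}\qquad\|q_f\|_*+\|q_f-Sq_f\|_{L^1}\le C.\tag{6.1}$$

Define $\sigma_f(w\circ f)=\langle q_f,w\rangle$. This is a multiple of $DP(f)$, so it annihilates $L_f\alpha$ whenever $\alpha(0)=0$, by (2.1). By (5.3), $\sigma_f(\mathbf u_f)=1+O(\varepsilon)$. Taking $\mathbf u$ close enough to $\mathbf u_g$ and $\delta$ small, we get
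$$|\sigma_f(v)|\le C\|v\|_{\gamma+1},\qquad\tfrac12\le\sigma_f(\mathbf u)\le2.\tag{6.2}$$

So $\{P=0\}$ is locally a $C^1$ graph, with slope bounded in $(\mathbb B^{\gamma+1})^*$ independently of $p$. Near a superstable map, all superstable maps have the same period, because the attracting cycle persists. In particular, the period cannot drop in a limit.

By continuation over the convex ball, each superstable map with $|t|<3\delta/4$ lies on a graph of superstable maps, with oscillation $O(\delta^2)$. These *superstable graphs* are disjoint, and they are isolated on each vertical line.

### 6.2. The leaves

**Proposition 6.1.** *Every infinitely renormalizable $f$ in the inner part of $\mathcal N$ lies on a graph contained in $W(f)$, called its leaf. The leaf is a monotone limit of superstable graphs from both sides. It coincides with $W(f)$ in a $C^s$-neighborhood of $f$.*

*Proof.* Let $\tau^+$ be the infimum of $\delta/2$ and of the superstable graphs passing above $f$. Define $\tau^-$ symmetrically. Both functions are Lipschitz for $\|\cdot\|_{\gamma+1}$.

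Consider the union of $\{f\}$, the graph of $(\tau^++\tau^-)/2$, and the open region $\{\tau^-<t<\tau^+\}$. This set is path-connected. It contains no superstable map, by construction and by the isolation property.

Each kneading symbol is therefore constant along any path in this set starting at $f$. In particular, such a path never reaches a map sending $1$ to $-1$. So the set lies in $W(f)$. By (2.2) the open region is empty, that is, $\tau^-=\tau^+=:\tau$. This constructs the leaf, and shows that two leaves are equal or disjoint.

Suppose maps of $W(f)$ off the leaf converge to $f$. Their leaves $\tau_i$ are squeezed between superstable graphs, so $\tau_i(0)\to\tau(0)$ with $\tau_i(0)\neq\tau(0)$. By §2.2, the analytic arc $g+t\mathbf u$ then lies in a single hybrid class. This is impossible, since it crosses both the leaf and superstable graphs. ∎

## 7. Transversal expansion

In this section we show that the part of $q_f$ living at level $m$ tends to zero. The reason is that pushing forward causes a bounded total amount of cancellation, while each level carrying definite mass causes a definite amount. This will give both the expansion and the uniqueness of tangent planes.

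### 7.1. Limit differentials

Let $f$ lie on a leaf, and let $\mathcal P=\bigcap_m\bigcup_j\Delta_{j,m}$. Take superstable maps converging to $f$ in $C^s$. Their differentials satisfy $|q|\le C|y|^{-\gamma-2}$ locally, by (6.1). As $\log|q|$ is subharmonic away from the poles, they form a normal family on $V\setminus\mathcal P$.

Along a subsequence, the differentials converge to a *limit differential* $q$. The functionals converge in $(\mathbb B^k)^*$ to a *limit functional* $\sigma$, which satisfies (6.2). Since $k>\gamma+1$, the integral formula for $\langle q,w\rangle$ passes to the limit, so $q$ determines $\sigma$.

At level $m$, put $q^{(m)}(z)=\lambda^2q(\lambda z)$. For a superstable map, the polar part of $q^{(m)}$ on $I$ is proportional to the differential $q^0$ of its $m$-th renormalization. This polar part defines a functional $\sigma^{(m)}$, and the chain rule gives
$$\sigma=\sigma^{(m)}\circ DR^m(f).\tag{7.1}$$
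The identity passes to the limit. If $f_m$ lies in the inner part of a chart, then $\sigma^{(m)}$ is proportional to a limit functional at $f_m$.

Let $\kappa_m$ be the norm of $\sigma^{(m)}$ in $(\mathbb B^k)^*$; thus $\kappa_0\asymp1$. Let $M_m$ be the mass of $|q|$ in the hyperbolic disk of radius two about the omitted point $i|\lambda_m|$. For bounded $\Omega\subset\mathbb C$ and small $\lambda_m$, Proposition 4.3 gives
$$\int_\Omega|y|^\gamma|q^{(m)}|\le C_\Omega(1+M_m).\tag{7.2}$$
At levels where Lemma 3.2 applies, a test function on $I$ can be cut off before it meets the other poles. At those levels, $\kappa_m\le C(1+M_m)$.

### 7.2. Cancellation along a cycle

**Lemma 7.1.** *Suppose that the real inverse branches $h_j$ of $F^{p-j}$ are defined on $\lambda Z$, for a fixed interval $Z$, with $|h_j'|\asymp|\Delta_j|/|\lambda|$. Suppose also that $\max_j|\Delta_j|$ is small. Then the complex extensions of $h_j$ to $\lambda\{x\in Z,\ |y|<1\}$ satisfy*
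$$|h_j(x+iy)-h_j(x)|\le C|y|\,|h_j'(x)|,$$
*and have complex dilatation $O(\max_j|\Delta_j|)$.*

*Proof.* Words do not expand $d$. So the distance between $h_j(x+iy)$ and $h_j(x+it)$, for $0<t<y$, is at most $\log(y/t)+C$. The same bound holds in the half-plane metric.

Letting $t\to0$ places $h_j(x+iy)$ in a horodisk at $h_j(x)$ of diameter $Cy|h_j'(x)|$. By (4.1), the dilatations of the factors then have sum at most $C\sum|\Delta_j|^{s-1}$. ∎

After affine rescaling, the $h_j$ thus lie in a compact family of real-symmetric quasiconformal embeddings. Their limits as $\max|\Delta_j|\to0$ are conformal.

Take $Z=[\frac14,\frac34]$. On this interval the lemma also covers the two branches $h_0^\pm$ of $F^{-p}$. Fix a small disk $D$ in the upper half-plane, close to the point $\frac12$. Then
$$h_j(\lambda D)\subset\{x\in\Delta_j,\ c|\Delta_j|\le|y|\le|\Delta_j|\},\qquad1\le j\le p.$$
So $X_m=\bigcup_{j=1}^ph_j(\lambda D)$ is a disjoint union. By Theorem 2.1(a), the sets $X_m$ at these levels have bounded overlap.

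Define the *loss*
$$\ell=|H_+^*q|+|H_-^*q|-|Sq|+2|q-Sq|\ge0,\qquad\ell_m=\int_{X_m}\ell .$$
For a superstable map, $\int_V\ell\le3\|q-Sq\|_{L^1}\le C$. By Fatou's lemma, the bound $\int_V\ell\le C$ persists for limit differentials. Hence
$$\sum_m\ell_m\le C.\tag{7.3}$$

In the next lemma, $h_j^*$ denotes the composition of the one-step operators $H_\pm^*$.

**Lemma 7.2.** *For $h_0=h_0^\pm$,*
$$\int_{\lambda D}\Big(|h_0^*q|-\operatorname{Re}\frac{h_0^*q\cdot\bar q}{|q|}\Big)\le\ell_m .$$

*Proof.* Put $A_j=h_j^*q$, so that $A_p=q$. Then $A_j=A_{j-1}+B_j+E_j$, where $B_j$ comes from the other inverse branch and $E_j=h_j^*(q-Sq)$. Let $K_j=|A_{j-1}|+|B_j|-|A_{j-1}+B_j|$. Then
$$|A_0|+\sum\big(|B_j|-K_j-|E_j|\big)\le|q|\le\operatorname{Re}\frac{A_0\bar q}{|q|}+\sum\big(|B_j|+|E_j|\big).$$
The integrand in the lemma is therefore at most $\sum(K_j+2|E_j|)$, whose integral is $\ell_m$. ∎

### 7.3. Levels with no cancellation

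We call a sequence of pairs (map on a leaf of $\mathcal N$, good level $m$) *tame* in either of two cases.

1. The map is fixed and $m\to\infty$.
2. The scaling factors $\lambda_m$ tend to zero, and the maps are renormalizations of possibly different maps. They are taken so deep that §3 applies at all later levels, with errors tending to zero along the sequence.

In both cases $\max_j|\Delta_j|\to0$. Along a subsequence, $f_m$ converges in $C^s$ to some $\hat g:\hat U\to\hat V$ from $\mathcal K$. By Lemma 3.2, after replacing $\hat V$ by an iterated preimage, its closure stays away from the rescaled intervals $\Delta_j$, $0<j<p$.

**Proposition 7.3.** *Choose limit differentials along a tame sequence, and suppose $\ell_m=o(1+M_m)$. Then $M_m\to0$ and $\kappa_m\to0$. Along a subsequence as above, $q^{(m)}\to0$ locally uniformly on $\hat V\setminus I$.*

*Proof.* We may replace each map by a sufficiently close superstable approximation. Put $\tilde q=q^{(m)}/(1+M_m)$. By (7.2), a subsequence converges to some $q_\infty$, locally uniformly off $\mathbb R$ and near each point of $\overline{\hat V}\setminus I$.

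Let $\hat T$ be the operator of Lemma 5.1 for $f_m$, with base map $\hat g$. The polar part of $\tilde q$ in $\hat V$ is a multiple of the differential $q^0$ of $f_m$. Hence $\tilde q-\hat T\tilde q\in\mathcal O_1(\hat V)$.

By Lemma 5.1(iii), these functions converge uniformly on $\hat V\setminus\hat U$. By the maximum principle they converge in $\mathcal O_1(\hat V)$, and their limit is
$$\psi=q_\infty-\hat g_*q_\infty .$$

*Claim: $\psi=0$.* Suppose not. Then $q_\infty\not\equiv0$.

By Lemma 7.1, the rescaled maps $h_0^\pm$ converge on $D$ to the inverse branches $\hat G_\pm$ of $\hat g$. The sums of the dilatations of their factors tend to zero, so their derivatives converge in $L^2(D)$. Thus the pull-backs of $\tilde q$ converge in $L^1(D)$ to $\hat G_\pm^*q_\infty$.

Lemma 7.2 now shows that the meromorphic functions $\hat G_\pm^*q_\infty/q_\infty$ are nonnegative on $D$. They are therefore positive constants. The set $\hat U\setminus\hat g^{-1}(I)$ is connected, so the two constants have a common value $c$, and
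$$q_\infty=c\,(q_\infty\circ\hat g)(\hat g')^2.\tag{7.4}$$

Consequently $\psi=(1-2c)q_\infty$. So $q_\infty$ is holomorphic on $\hat V$, apart from a possible pole at $1$. Since $\hat g(1)\ne1$, equation (7.4) rules out that pole as well. The same equation then makes $q_\infty$ vanish at $0$ and at all its iterated preimages. These form an infinite subset of the compact filled Julia set, so $q_\infty\equiv0$. This contradiction proves the claim.

Now (5.2), applied on $\hat V$, gives $\|\tilde q\|_*\to0$. Hence $q_\infty=0$, so $M_m/(1+M_m)\to0$. The remaining assertions follow, using (5.1). ∎

### 7.4. Exponential decay

Fix finitely many charts whose inner parts cover $\mathcal K$.

**Proposition 7.4.** *There is $\theta<1$, independent of $f$, such that $\kappa_m=O(\theta^m)$ for every limit functional at $f$.*

*Proof.* We first find uniform $C$ and $N$ with the following property. For all large $n$, every limit functional at $f_n$ satisfies
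$$\kappa_m\le C\kappa_0\ \text{ for all }m,\qquad\kappa_m\le\tfrac12\kappa_0\ \text{ for some }m\le N.\tag{7.5}$$
Here levels are counted from $f_n$.

*Good levels.* There are uniform $\lambda_*,c,C>0$ such that, at good levels with $|\lambda_m|\le\lambda_*$,
$$\kappa_m\le C,\qquad\text{and}\qquad\kappa_m>\tfrac12\kappa_0\ \Longrightarrow\ \ell_m\ge c.$$
Otherwise we obtain a tame sequence with either $M_m\to\infty$, or $\ell_m\to0$ while $\kappa_m\not\to0$. Both contradict Proposition 7.3.

By Theorem 2.1(a), only boundedly many levels have $|\lambda_m|>\lambda_*$. At the good ones, $\kappa_m$ is bounded by Lemma 3.2 and (5.1). By (7.3), only boundedly many good levels have $\kappa_m>\kappa_0/2$. At least every second level is good, so the second half of (7.5) follows.

*Bad levels.* It suffices to prove $\kappa_m\le C\kappa_{m-1}$. Otherwise, along some sequence, $f_{m-1}\to g\in\mathcal K$ and $\sigma^{(m)}/\kappa_m\to\hat\sigma$ with $\hat\sigma\circ DR(g)=0$, where $R$ is period doubling. By (6.2), $\hat\sigma$ is nonzero on some polynomial.

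So it is enough to solve
$$v\circ g+(g'\circ g)\,v=v_1\quad\text{on }\Delta_0,\qquad v\in\mathbb B^r,$$
for every even polynomial $v_1$ vanishing at $0$. If $\Delta_0\cap\Delta_1=\emptyset$, take $v=0$ on $\Delta_0$ and use the equation to define $v$ on $\Delta_1$.

Otherwise the two intervals meet at a fixed point with multiplier $\nu<-1$. On jets at that point, the left side is triangular with diagonal entries $\nu^j+\nu\ne0$. We first match the jets to order greater than $r$ with a polynomial, and then treat the remainder as before. This proves (7.5).

Finally, $\sigma^{(n)}$ is proportional to a limit functional at $f_n$. Hence (7.5) can be iterated, and gives $\kappa_{n+m}\le C2^{-m/N}\kappa_n$. ∎

### 7.5. Tangent spaces

**Proposition 7.5.** *A map $f$ on a leaf has only one limit differential.*

*Proof.* Let $q$ be the difference of two of them. The formula for $T-S$ in Lemma 5.1 makes sense for any function holomorphic off $\mathbb R$ with finite norm $\|\cdot\|_*$. It passes to our limits, because $s-2>\gamma$ gives uniform integrability. The term $\chi$ in (6.1) cancels in the difference, so
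$$\|q-Sq\|_{L^1}\le C\varepsilon\|q\|_* .$$
We do not know that $q$ is integrable, so we use (4.2), with $w_*=w_0$ and a set $Y$ covering $\mathcal P$.

By (7.3), Proposition 7.3 applies to both differentials along a sequence of good levels. Fix a small symmetric neighborhood $\Omega\Subset\hat V$ of $I$, and put
$$Y=\bigcup_{j=1}^ph_j(\lambda\Omega).$$
Theorem 2.1, applied to $F|\mathbb R$, shows that Lemma 7.1 holds on $\Omega$. So $Y$ is a neighborhood of $\mathcal P$ whose height tends to zero, and $q$ is integrable outside it.

The set $h_1(\lambda\Omega)$ contains the $c\lambda^2$-neighborhood of $\Delta_1$. It therefore contains $F(\lambda\Omega')$, for a fixed neighborhood $\Omega'$ of $I$. Hence $Y^{\rm ex}\subset\lambda(\Omega\setminus\Omega')$, and $\int_{Y^{\rm ex}}|q|\to0$ by Proposition 7.3.

Let $m\to\infty$ in (4.2) and apply Luecking's theorem. We get $\|q\|_*\le C\varepsilon\|q\|_*$, so $q=0$. ∎

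Write $\sigma_f$ for the unique limit functional. By a diagonal argument, $f\mapsto\sigma_f\in(\mathbb B^k)^*$ is continuous on the union of the leaves, for the $C^s$ topology.

The derivatives of the superstable graphs approaching a leaf are bounded and converge pointwise. Integrating along segments gives the following.

**Corollary 7.6.** *Each leaf is a $C^1$ graph, with derivative $-\sigma_f/\sigma_f(\mathbf u)$ at its point $f$.*

## 8. Proof of the hyperbolic picture

We now prove Theorem 2.3. Let $f\in\mathbb V^r$ be infinitely renormalizable. By Lemma 3.1, for large $n$ the map $f_n$ lies well inside the inner part of one of our finitely many charts.

### 8.1. The global stable manifolds

Let $\tau$ be the leaf of $f_n$, and put $\Phi(g+w+t\mathbf u)=t-\tau(w)$. By Proposition 6.1, $W(f)$ is the zero set of $\Phi\circ R^n$ near $f$.

The derivative $D\Phi$ is continuous from the $C^s$ topology to $(\mathbb B^k)^*$. The map $R^n$ is continuous into $C^s$ and $C^1$ into $C^k$. So $\Phi\circ R^n$ is $C^1$, and its derivative at $f$ is a nonzero multiple of $\sigma_{f_n}\circ DR^n(f)$.

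To see that this functional is nonzero, we use a local perturbation as in [FMP, §9.1]. Choose a $C^r$ function $w$ that vanishes on $\Delta_1,\dots,\Delta_{p-1}$ and satisfies $w(\lambda f_n(x))=\lambda\mathbf u(x)$. Then $DR^n(f)(w\circ f)=\mathbf u$, and $\sigma_{f_n}(\mathbf u)\neq0$.

The implicit function theorem gives the manifold structure. We let $\pi_f$ be the normalization of $\sigma_{f_n}\circ DR^n(f)$. Its continuity follows from that of $\sigma$, which proves (i). Part (iii) follows from (7.1) and Proposition 7.4.

### 8.2. A uniform Lipschitz estimate

**Lemma 8.1.** *If $f$ and $\tilde f$ lie on the same leaf, then for all $m$*
$$\|R^mf-R^m\tilde f\|_{L^1(I)}\le C\|f-\tilde f\|_k,$$
*where $C$ depends only on the chart.*

*Proof.* Let $v$ be tangent to the leaf at $f$. Apply Theorem 2.4 at superstable maps converging to $f$. The coefficients $t$ tend to $\sigma_f(v)/\sigma_f(\mathbf u)=0$, and the functions $\alpha$ are equicontinuous. In the limit,
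$$v=L_f\alpha,\qquad\alpha(0)=0,\qquad\|\alpha\|_Z\le C\|v\|_k .$$

By (2.1), $DR^m(f)v=L_{f_m}\alpha_m$, where $\alpha_m(x)=(\alpha(\lambda x)-x\alpha(\lambda))/\lambda$. The $L^1(\mathbb C)$ norm of
$$\frac1\lambda\Big(\frac1{z-\lambda x}-\frac x{z-\lambda}-\frac{1-x}z\Big)$$
is independent of $\lambda$ and bounded for $x\in I$. So $|\alpha_m|\le C\|\alpha\|_Z$.

As $f_m$ is unimodal, $\int_I|f_m'|\le4$. Hence $\|DR^m(f)v\|_{L^1}\le C\|v\|_k$. Integrate this along the lift to the leaf of a straight segment. ∎

### 8.3. Exponential convergence

Let $e_n$ be given by Lemma 3.1, and let $\hat e_n=e_n+t_n\mathbf u$ be its vertical projection to the leaf of $f_n$. Leaves are uniformly Lipschitz, so $|t_n|\le C\theta_0^n$. Thus $\hat e_n$ is quadratic-like with a definite modulus, and it has the combinatorial type of $f_n$. By Lemma 8.1,
$$\|f_{n+m}-R^m\hat e_n\|_{L^1}\le C\theta_0^n\quad\text{for all }m.$$

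Do the same for $\tilde f\in W(f)$, and apply Theorem 2.2 to the two analytic maps. This gives
$$\|f_{n+m}-\tilde f_{n+m}\|_{L^1}\le C(\theta_0^n+\theta_1^m).$$
Taking $m=n$ and $m=n+1$, we see that $\|f_n-\tilde f_n\|_{L^1}$ decays exponentially, at an absolute rate.

By Lemma 3.1, the same is true of $\|e_n-\tilde e_n\|_{L^1}$. These maps are holomorphic and uniformly bounded on a fixed neighborhood of $I$. By interpolation, $\|e_n-\tilde e_n\|_r$ decays exponentially too. A last application of Lemma 3.1 gives (ii), and Theorem 2.3 is proved. ∎
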